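\documentclass[11pt, reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Geo}{\mathcal{G}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title[Nearly geodesic flows]{Nearly geodesic flows on hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that there is a universal constant $\delta_0>0$ such that every uniformly quasigeodesic flow on a hyperbolic $3$-manifold of finite volume has an orbit which strays more than $\delta_0$ from its geodesic. Thus Zeghib's theorem on the nonexistence of geodesic foliations holds with a gap that is independent of the manifold. We deduce universal lower bounds for the curvature of a foliation by curves, and for the variation in length of a closed $1$-form.
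\end{abstract}

\maketitle

\section{Motivation and statement of results}

A theorem of Zeghib from 1993 says that a closed hyperbolic $3$-manifold has no continuous foliation by geodesics \cite{Zeghib}. Flows whose orbits are \emph{quasi}geodesics, on the other hand, are plentiful. They were first studied by Cannon and Thurston on manifolds which fiber over the circle \cite{CT}. Fenley and Mosher found them on every closed oriented hyperbolic $3$-manifold with positive first Betti number \cite{FM}, and Fenley showed that they include all Anosov flows on such manifolds that are not $\R$-covered, whatever the Betti number \cite{Fenley}. Their coarse geometry and dynamics are by now well understood; see \cite{Calegari,Frankel,FL}.

It seems to have remained unknown how close these flows can come to being geodesic. Can the orbits be straightened to within an arbitrarily small error, if we are free to vary the flow, to pass to finite covers, or to change the manifold altogether? Here we show that they cannot.

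By a \emph{flow} we mean a continuous action of $\R$ without fixed points, and hyperbolic manifolds are always complete. Let $\phi_t$ be the lift to $\HH^3$ of a flow on a hyperbolic $3$-manifold. We use two measures of straightness.
\begin{itemize}
\item The flow is \emph{$K$-efficient} if every orbit segment of $\phi_t$ has length at most $K$ times the distance between its ends.
\item The flow is \emph{$\delta$-straight} if $(x,t)\mapsto\phi_t(x)$ extends to a continuous map from $\HH^3\times[-\infty,\infty]$ to $\HH^3\cup\partial\HH^3$, the values $e^\pm(x)$ at $t=\pm\infty$ are distinct points of $\partial\HH^3$, and the orbit of $x$ stays within distance $\delta$ of the geodesic from $e^-(x)$ to $e^+(x)$.
\end{itemize}
By the Morse lemma, a uniformly quasigeodesic flow is $\delta$-straight for some $\delta$. On a closed manifold every quasigeodesic flow is uniformly quasigeodesic \cite[Lemma~3.10]{Calegari}.

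The simplest examples come from a smooth closed $1$-form $\omega$ with $1\le|\omega|\le K$. On $\HH^3$ the form has a $K$-Lipschitz primitive, which increases at least at unit rate along its gradient lines. The gradient flow is therefore $K$-efficient. Every closed fibered manifold carries such a form for some $K$, and by Agol's theorem every closed hyperbolic $3$-manifold has a fibered finite cover \cite{Agol}.

\begin{remark}
Even for a fixed closed manifold, a gap does not follow from Zeghib's theorem by taking a limit. Straightness places no bound on how quickly the direction of the flow changes from one orbit to the next, so the limiting geodesics may intersect one another everywhere; see Example~\ref{ex:wild}.
\end{remark}

Our main result is the following.

\begin{theorem}\label{thm:main}
There is a constant $\delta_0>0$ such that no hyperbolic $3$-manifold of finite volume carries a $\delta_0$-straight flow.
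\end{theorem}

\begin{corollary}\label{cor:main}
There are constants $K_0>1$ and $\kappa_0>0$ such that, on every hyperbolic $3$-manifold of finite volume,
\begin{enumerate}[(a)]
\item no flow is $K_0$-efficient;
\item every smooth foliation by curves has a leaf whose geodesic curvature exceeds $\kappa_0$ at some point;
\item no smooth closed $1$-form satisfies $1\le|\omega|\le K_0$ everywhere.
\end{enumerate}
\end{corollary}

Part (c) says that fibrations over the circle stay a definite distance away from being Riemannian submersions. We do not use Zeghib's theorem, so we also obtain a new proof of it.

The argument is by contradiction and gives no value for the constants. It also depends on the fact that curves can link in dimension three. This leaves two problems.

\begin{question}
What is the infimum of the numbers $K$ for which some closed hyperbolic $3$-manifold carries a $K$-efficient flow? Does Theorem~\ref{thm:main} hold in higher dimensions?
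\end{question}

\section{Proof of the main result}

Let $G$ be the isometry group of $\HH^3$, and let $\Geo$ be the space of oriented geodesics, written as pairs $\ell=(\ell^-,\ell^+)$ of endpoints. The closed subsets of $\Geo$ form a compact metrizable space in the Chabauty topology. Here $\F_j\to\F$ means that each element of $\F$ is a limit of elements $\ell_j\in\F_j$, and that each subsequential limit of such elements belongs to $\F$.

For the lift $\phi$ of a $\delta$-straight flow, let $\F(\phi)$ be the closure in $\Geo$ of the set of all $(e^-(x),e^+(x))$. A \emph{limit family} is a limit of sets $\F(\phi^j)$, where $\phi^j$ is a lift of a $\delta_j$-straight flow on a manifold of finite volume and $\delta_j\to0$. The limit families form a compact $G$-invariant set $\X$. We call the elements of a limit family its \emph{leaves}. They need not be disjoint, but they cover $\HH^3$, because every point lies within $\delta_j$ of an element of $\F(\phi^j)$. Reversing all leaves gives another limit family, so the two ends of a leaf play symmetric roles.

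We often work in the upper half-space model, with boundary $\C\cup\{\infty\}$. The \emph{shadow} of a leaf with both endpoints in $\C$ is the open segment between them. A \emph{limit shadow} is an open segment or ray which is a limit of shadows: the endpoints converge, except that one may tend to infinity with convergent argument. In particular, every shadow is a limit shadow.

The first lemma records what remains in the limit of the disjointness of the orbits.

\begin{lemma}\label{lem:link}
Let $\F$ be a limit family containing $(0,\infty)$. There are paths $c_j\colon[0,1]\to\C$ with $c_j(0)\to0$ and $|c_j(1)|\to\infty$ such that the following hold along every subsequence.
\begin{enumerate}[(a)]
\item If $a\in\C$ is a limit of points on the $c_j$, then $(a,\infty)\in\F$.
\item Let $\sigma$ be a limit shadow, $\lambda$ the line containing it, and $R\subset\C$ a compact set with $R\cap\lambda\subset\sigma$. Then there are no subpaths of the $c_j$ which lie in $R$ and whose two ends converge to points strictly on opposite sides of $\lambda$.
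\end{enumerate}
\end{lemma}

\begin{proof}
Write $\F=\lim\F(\phi^j)$, with endpoint maps $e_j^\pm$, and assume $\delta_j\le\log2$. Choose points $x_j$ with $e_j^-(x_j)\to0$ and $e_j^+(x_j)\to\infty$, and numbers $\rho_j\to\infty$ with $|e^+_j(x_j)|>2\rho_j$. Let $U_j$ be the component of the open set $\{|e_j^+|>\rho_j\}$ containing $x_j$. It is a union of orbits.

We claim that $|e_j^-|>\rho_j$ somewhere on $U_j$. If not, then both $|e^-_j|$ and $|e_j^+|$ are at most $\rho_j$ on $\partial U_j$. By straightness, $\partial U_j$ then lies in the closed Euclidean ball of radius $2\rho_j$ about $0$. The complement of this ball in $\HH^3$ is connected and meets the orbit of $x_j$, so it is contained in $U_j$. But the image of $e_j^-$ is invariant under a lattice, hence dense in $\partial\HH^3$. An orbit with $|e_j^-|>2\rho_j$ leaves the ball and so lies in $U_j$, a contradiction.

There is thus a path $y_j$ in $U_j$ which starts at $x_j$ and stops when $|e_j^-|$ first equals $\rho_j$. Put $c_j=e_j^-\circ y_j$. Since $e_j^+\circ y_j\to\infty$ uniformly, (a) holds.

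Suppose that (b) fails. By shortening the subpaths and passing to a subsequence, we may replace $R$ by its intersection with an arbitrarily thin closed strip about $\lambda$. After replacing $\sigma$ by a nearby shadow, we may therefore assume that $\sigma$ is the shadow of a leaf $\ell$, and that $R$ lies in the open disk $D$ with diameter $\sigma$.

Choose orbits $o_j$ of $\phi^j$ whose endpoints converge to those of $\ell$. Close up $o_j$ by a semicircle in $\C$ joining its endpoints, so that these semicircles converge to one half of $\partial D$. This gives a loop $B_j$ in $S^3=\R^3\cup\{\infty\}$. For each parameter $s$ of the $j$th subpath, close up the orbit of $y_j(s)$ by the mirror image of its geodesic in the lower half-space. This gives a loop $C_j(s)$ which depends continuously on $s$.

For large $j$ the loop $C_j(s)$ meets $\C\cup\{\infty\}$ in one point of $R$ and one point near $\infty$, and neither lies on the semicircle. In particular the orbit of $y_j(s)$ is different from $o_j$, hence disjoint from it. So $C_j(s)$ is disjoint from $B_j$, and their linking number does not depend on $s$.

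Now let $s$ be one end of the subpath, with $c_j(s)\to a\notin\lambda$. The geodesics $(a,\infty)$ and $\ell$ are a positive distance apart. For large $j$ we may therefore homotope each of the two orbits onto its geodesic, inside the $\delta_j$-neighborhood of that geodesic, without the loops meeting. The linking number is then that of the vertical line over $a$ with the loop formed by $\ell$ and half of $\partial D$. It is $\pm1$ if $a$ lies in the corresponding half-disk, and $0$ if $a$ lies in the other half. The two ends of the subpath give different values, a contradiction.
\end{proof}

Say that $\sigma$ \emph{crosses} a segment $I$ if it meets the interior of $I$ transversely. A nondegenerate compact segment $I\subset\C$ is a \emph{barrier} if $(a,\infty)\in\F$ for all $a\in I$ and no shadow crosses $I$. Crossing is an open condition, so no limit shadow crosses a barrier, and a nondegenerate limit of barriers is a barrier. Taking for $R$ a thin neighborhood of $I$, we obtain from Lemma~\ref{lem:link}:
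\begin{equation}\label{eq:barrier}
\text{\emph{A nondegenerate segment which is a Hausdorff limit of subpaths of the $c_j$ is a barrier.}}
\end{equation}

We now divide the leaves into two classes. A tangent direction $w$ to $\partial\HH^3$ at $\ell^+$ is an \emph{approach direction} for the leaf $\ell$ if there are leaves $\ell_k\to\ell$ such that $\ell_k^+\ne\ell^+$ and the direction from $\ell^+$ to $\ell_k^+$ tends to $w$. The approach directions form a closed set. The leaf is \emph{forward wild} if every direction at $\ell^+$ is an approach direction, and \emph{backward wild} if the same holds at $\ell^-$. It is \emph{tame} if it is neither. These notions are $G$-invariant, and each class gets its own lemma.

\begin{lemma}\label{lem:wild}
Let $\mu$ be a $G$-invariant probability measure on $\X$. For $\mu$-almost every $\F$, the union of the wild leaves has volume zero.
\end{lemma}

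\begin{lemma}\label{lem:tame}
Let $\mu$ be a $G$-invariant probability measure on $\X$. For $\mu$-almost every $\F$, the union of the tame leaves has volume zero.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the manifolds $\Gamma_j\backslash\HH^3$ have finite volume and carry $\delta_j$-straight flows with lifts $\phi^j$, where $\delta_j\to0$. Push forward the Haar probability measure of $\Gamma_j\backslash G$ by the map $\Gamma_jg\mapsto g^{-1}\F(\phi^j)$. The resulting measures are $G$-invariant, and a subsequence converges weakly to a $G$-invariant probability measure supported on $\X$. The leaves of a limit family cover $\HH^3$, which contradicts Lemmas~\ref{lem:wild} and~\ref{lem:tame}.
\end{proof}

For the first lemma we show that wild leaves bound half-planes which cannot pass through each other. For the second we show that tame leaves preserve volume and almost never meet, and then apply recurrence.

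Both proofs use an averaging principle. Let $g_t$ be the geodesic flow on $T^1\HH^n$. Let $m$ be a random measure on $T^1\HH^n$ whose law is invariant under isometries, and whose projection to $\HH^n$ is at most twice the volume. Isometries act transitively on $T^1\HH^n$, so
\begin{equation}\label{eq:average}
\text{\emph{the expectation $\EE m$ is a finite multiple of Liouville measure, and hence is $g_t$-invariant.}}
\end{equation}

We add a word on measurability. A leaf $\ell$ fails to be forward wild exactly when, for some $k$, there is an open spherical sector with vertex $\ell^+$ and with radius and angle $1/k$ which contains the forward endpoint of no leaf starting at distance less than $1/k$ from $\ell^-$. For fixed $k$ this is a closed condition on $(\F,\ell)$. Thus wildness and tameness are Borel conditions. The events used below are Borel, or are projections of Borel sets, and so they are universally measurable.

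\begin{proof}[Proof of Lemma~\ref{lem:wild}]
By symmetry it suffices to treat forward wild leaves. A \emph{wall} is an open totally geodesic half-plane, bounded by a forward wild leaf, which is a union of leaves and which no leaf meets transversely.

\step{Step 1: Every forward wild leaf bounds a wall.}
Place the leaf at $(0,\infty)$. Wildness says that every open ray from $0$ is a limit shadow. Fix $k\ge2$. For large $j$, the path $c_j$ has a subpath in the annulus $A=\{1/k\le|z|\le k\}$ which joins its two boundary circles.

The oscillation of the argument along these subpaths tends to zero. Otherwise, for some fixed $0<\theta<\pi$, infinitely many of them would have a piece that stays in a sector of angle $\theta$ and joins its two sides. Pass to a subsequence along which the sectors converge. Then Lemma~\ref{lem:link}(b) is violated, with $\sigma$ the ray bisecting the limit sector and $R$ the intersection of $A$ with a slightly wider sector.

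So a subsequence of the subpaths converges to a radial segment across $A$, which is a barrier by \eqref{eq:barrier}. Let $k\to\infty$ and take a limit of the directions. We obtain an open ray from $0$ all of whose compact subsegments are barriers. The vertical half-plane over this ray is a wall.

\step{Step 2: Two walls which meet lie in the same plane.}
Suppose that walls $\Pi$ and $\Pi'$ share a point $x$, and that their planes intersect in a geodesic $\gamma$. A leaf in $\Pi$ through $x$ is not transverse to $\Pi'$, so it is $\gamma$. Thus $\gamma\subset\Pi$, and likewise $\gamma\subset\Pi'$.

We may and do restrict the term \emph{wall} to half-planes of the kind constructed in Step~1, in which every geodesic ending at the forward endpoint of the boundary leaf is itself a leaf. Place the boundary leaf of $\Pi$ at $(0,\infty)$. Then $\gamma$ is the vertical line over some $a\ne0$, and $\Pi'$ lies over a line $\lambda'$ which passes through $a$ but not through $0$. The ideal arc of $\Pi'$ contains $a$ and $\infty$, so $\Pi'$ contains all the vertical lines over one of the two open half-lines of $\lambda'$ issuing from $a$. Some ray from $0$ crosses this half-line. That ray is a limit shadow, so some leaf meets $\Pi'$ transversely, a contradiction.

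\step{Step 3: Plane sections have zero area.}
Fix a totally geodesic plane $Q$, and consider the complete geodesics of the form $Q\cap\Pi$ with $\Pi$ a wall. By Step~2 they are pairwise disjoint, so their closure $L_Q$ is a geodesic lamination of $Q$. Its law is invariant under the isometries of $Q$. Define a measure on $T^1Q$ by
\[
m(B)=\int_Q\#\{v\in B\cap T_x^1Q : v\text{ is tangent to }L_Q\}\,dx .
\]
The oriented geodesics of $L_Q$ near a given one are linearly ordered, and both endpoints move monotonically. They therefore lie on a Lipschitz arc $s\mapsto\gamma_s$ of unit speed geodesics. By the area formula, $m$ is given on them by $|J_s(t)|\,ds\,dt$, where $J_s(t)$ is the normal component of $\partial_s\gamma_s(t)$.

This component is a linear combination of $e^t$ and $e^{-t}$, so $J_s(t+1)+J_s(t-1)=2\cosh(1)J_s(t)$. It follows that
\[
m(g_1B)+m(g_{-1}B)\ge2\cosh(1)\,m(B)
\]
for every Borel set $B$. For bounded $B$, take expectations and use \eqref{eq:average} to get $\EE m(B)=0$. Hence $L_Q$ almost surely has area zero.

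\step{Step 4: The planes of the walls cover a null set.}
Almost surely, $L_Q$ has area zero for all $Q$ in a fixed countable dense set of planes. Let $\Pi_0$ be any open half-plane. Choose $Q$ in this set which cuts $\Pi_0$ in a geodesic with both endpoints interior to the ideal arc of $\Pi_0$. In the Klein model, choose affine coordinates $(p,z)\in\R^2\times\R$ in which $\Pi_0\subset\{z=0\}$ and $Q$ is vertical. Let $D\subset\Pi_0$ be a closed disk centered on $Q$.

Every wall sufficiently close to $\Pi_0$ meets $Q$ in a complete geodesic, lies in the graph of an affine function $f$, and contains the part of this graph over $D$. Let $\mathcal A$ be the set of these functions. By Fubini's theorem there is a point $p\in Q$ in the interior of $D$ for which $\{f(p):f\in\mathcal A\}$ is a null set. By Step~2, the difference of two distinct elements of $\mathcal A$ has no zero on $D$. Hence
\[
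\|f-f'\|\le C\,|f(p)-f'(p)|\qquad(f,f'\in\mathcal A),
\]
for a fixed norm on affine functions and a constant $C$ depending only on $p$ and $D$. So $\mathcal A$ is a Lipschitz image of a null subset of $\R$, and the union of the graphs has volume zero.

Countably many such neighborhoods cover the space of half-planes. By Step~1, the planes of the walls contain all forward wild leaves.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tame}]
The first three steps apply to every $\F\in\X$. Define a measure on $T^1\HH^3$ by
\[
m(B)=\int_{\HH^3}\#\{v\in B\cap T^1_x\HH^3 : v\text{ is the direction of a tame leaf}\}\,dx .
\]
We must show that $m=0$ almost surely.

\step{Step 1: The measure $m$ is invariant under $g_t$.}
Let $\ell$ be tame. Among three fixed stereographic charts with distinct poles, choose one containing both endpoints of $\ell$. In this chart there are nonempty open cones $\Sigma^-,\Sigma^+$ with vertex $0$, and a product of disks $V\subset\Geo$ containing $\ell$, such that
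\begin{equation}\label{eq:cone}
a\notin\ell^-+\Sigma^-\quad\text{and}\quad b\notin\ell^++\Sigma^+\qquad\text{for every leaf }(a,b)\in V.
\end{equation}
The cones and disks can be chosen from a countable list. So the tame leaves are partitioned into countably many Borel sets $E$, on each of which \eqref{eq:cone} holds with the same data.

Differences of backward endpoints of leaves in $E$ avoid $\pm\Sigma^-$, so these endpoints lie on a compact Lipschitz graph $\alpha$. Likewise the forward endpoints lie on a compact Lipschitz graph $\beta$. Thus $E\subset\alpha\times\beta$. We parametrize both arcs by arclength.

Moving the backward endpoint of a geodesic produces a normal Jacobi field equal to $e^{-t}$ times a parallel field. Moving the forward endpoint produces $e^t$ times a parallel field. The area spanned by two such fields does not depend on $t$. By the area formula, the part of $m$ carried by $E$ therefore has the form
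\[
J(a,b)\,da\,db\,dt ,
\]
which is invariant under $g_t$. Moreover, $J(a,b)=0$ exactly when the two fields are tangent to a common totally geodesic plane, that is, when some circle is tangent to $\alpha$ at $a$ and to $\beta$ at $b$.

\step{Step 2: Generic leaves.}
Call a circle \emph{special} if it meets one of the countably many arcs $\alpha,\beta$ in a set of positive length. Two circles share at most two points, so there are only countably many special circles. Call a leaf $(a,b)\in E\subset\alpha\times\beta$ \emph{generic} if the following hold.
\begin{enumerate}[(i)]
\item The arcs $\alpha$ and $\beta$ have unit tangent vectors at $a$ and $b$, and no circle is tangent to both at these points.
\item No special circle contains both $a$ and $b$.
\item The point $a$ is a density point in $\alpha$ of the set
\[
A_b=\bigl\{a' : (a',b)\in E\text{ and $b$ is a density point in $\beta$ of }\{b':(a',b')\in E\}\bigr\},
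\]
and the same holds with the two ends exchanged.
\end{enumerate}
The measure $m$ is carried by the generic leaves. For (i) this follows from Step~1. For (ii), the planes spanned by the special circles have volume zero. For (iii), apply the Lebesgue density theorem and Fubini's theorem, first in one variable and then in the other.

\step{Step 3: Two generic leaves which meet agree up to orientation.}
Suppose that $\ell=(0,\infty)\in E\subset\alpha\times\beta$ is generic and meets a generic leaf $\ell'$ in a single point. The shadow $\sigma$ of $\ell'$ contains $0$. Let $\lambda$ be the line containing $\sigma$, so that the circle $\lambda\cup\{\infty\}$ bounds the plane spanned by $\ell$ and $\ell'$.

We first find a barrier in $\lambda$. By (i) for $\ell'$, one of the two arcs belonging to $\ell'$ is transverse to $\lambda$ at the corresponding endpoint. By (iii), we can move that endpoint slightly to either side of $\lambda$, keeping the other fixed, and still have a leaf. So there are shadows converging to $\sigma$ which pass on either side of $0$.

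Let $R$ be a closed disk about $0$ with $R\cap\lambda\subset\sigma$, and follow each path $c_j$ until it first reaches $\partial R$. These subpaths cannot accumulate at a point $p\notin\lambda$. Indeed, the line of one of the nearby shadows would strictly separate $0$ from $p$, contrary to Lemma~\ref{lem:link}(b). So a subsequence converges to a nondegenerate segment $I\subset\lambda$ containing $0$, and $I$ is a barrier by \eqref{eq:barrier}.

The arc $\beta$ runs out to $\infty$ in two opposite directions $\pm w$. Suppose that $w$ is not parallel to $\lambda$. For $a'\in A_\infty$, both open rays from $a'$ in the directions $\pm w$ are limit shadows. Neither can cross $I$. So if the line $a'+\R w$ meets the interior of $I$, then $a'\in I$.

By (i), the tangent to $\alpha$ at $0$ is not parallel to $w$. Hence $a'+\R w$ does meet the interior of $I$ for all $a'\in\alpha$ close to $0$ on at least one side. By (iii), the line $\lambda$ then contains a subset of $\alpha$ of positive length. This contradicts (ii).

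Therefore $\beta$ is tangent to the circle $\lambda\cup\{\infty\}$. Exchanging the two ends shows that $\alpha$ is tangent to the same circle, which contradicts (i). This completes Step~3. In particular, the projection of $m$ to $\HH^3$ is at most twice the volume.

\step{Step 4: Recurrence.}
Given $v\in T^1\HH^3$, choose half-space coordinates in which $v$ points upward and is based at height $1$ over $0$. Put
\[
F_v=\{a\in\C:(a,\infty)\in\F\}.
\]
This closed set is well defined up to an orthogonal map, and $F_{g_{-t}v}=e^tF_v$. Say that $v$ is \emph{$\varepsilon$-flat} if there is a closed half-plane $P\subset\C$, with $0\in\partial P$, such that every point of $F_v$ of modulus less than $1/\varepsilon$ is within $\varepsilon$ of $P$, and every such point of $\partial P$ is within $\varepsilon$ of $F_v$.

If $v$ is the direction of a generic leaf, then $g_{-t}v$ is $\varepsilon$-flat for all large $t$. To see this, let $T$ be the tangent line of $\alpha$ at $0$. By (iii), the subsets $e^tA_\infty$ of $e^tF_v$ converge to $T$. By \eqref{eq:cone}, read in the chart of Step~1, the part of $F_v$ near $0$ misses a fixed cone placed at each point of $A_\infty$. The change of chart becomes linear under magnification. So every limit of the sets $e^tF_v$ contains $T$ and misses $T+\Sigma$ for some nonempty open cone $\Sigma$. It therefore lies in a closed half-plane bounded by $T$.

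Fix $\varepsilon$, and let $B$ be the set of vectors $v$ which are not $\varepsilon$-flat, but for which $g_{-n}v$ is $\varepsilon$-flat for every integer $n\ge1$. The sets $g_nB$ are pairwise disjoint and depend equivariantly on $\F$. By Step~3 we may apply \eqref{eq:average} to $m$ and to its restriction $m|_B$. Together with Step~1, this gives
\[
\EE(m|_{g_nB})=(g_n)_*\EE(m|_B)=\EE(m|_B)\qquad\text{for all }n.
\]
The sum of these measures is at most the locally finite measure $\EE m$, so they all vanish. Every direction of a generic leaf which is not $\varepsilon$-flat lies in some $g_nB$. Hence, almost surely, $m$-almost every $v$ is $\varepsilon$-flat for every rational $\varepsilon>0$. For such $v$, letting $\varepsilon\to0$ gives a closed half-plane $P$ with
\begin{equation}\label{eq:flat}
0\in\partial P\subset F_v\subset P .
\end{equation}

\step{Step 5: Conclusion.}
A subset of the plane contains at most two lines such that the set lies on one side of each. Indeed, such lines must be parallel, and none can lie between two others. So for each $b\in\partial\HH^3$, the backward endpoints of those leaves $(a,b)$ which satisfy \eqref{eq:flat} lie on at most two circles through $b$.

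If $m\ne0$, then for some $E$ the generic leaves satisfying \eqref{eq:flat} have positive measure in $\alpha\times\beta$. By Fubini's theorem, there is a point $b$ for which their backward endpoints have positive length in $\alpha$. One of the two circles through $b$ is then special and contains both endpoints of a generic leaf. This contradicts (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By the Morse lemma there is a least constant $\delta(K)$ such that every $K$-efficient arc in $\HH^3$, finite or infinite, stays within $\delta(K)$ of the geodesic with the same ends. We have $\delta(K)\to0$ as $K\to1$. Indeed, if $K_j\to1$, then $K_j$-efficient arcs through a fixed point subconverge to a geodesic arc, and by the Morse lemma their ends converge to its ends.

In a $K$-efficient flow each half-orbit has infinite length, since otherwise it would converge to a fixed point. So each orbit has two distinct endpoints at infinity. Suppose that $x_i\to x$ and $t_i\to\infty$, allowing $t_i=\infty$. For each fixed $T>0$ and all large $i$, the geodesic from $x_i$ to $\phi_{t_i}(x_i)$ passes within $\delta(K)$ of $\phi_T(x_i)$. Hence $\phi_{t_i}(x_i)\to e^+(x)$, and similarly in negative time. The flow is therefore $\delta(K)$-straight, and (a) follows from Theorem~\ref{thm:main}.

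For (b), consider a unit speed curve in $\HH^3$ with curvature at most $\kappa<1$. Let $r$ be the distance from its initial point, and write $r'=\cos\theta$ with $\theta\in[0,\pi]$. Then $r'=1$ initially, and
\[
r''\ge\coth r\,\sin^2\theta-\kappa\sin\theta\ge\sin\theta\,(\sin\theta-\kappa).
\]
So $r'$ never falls below $\sqrt{1-\kappa^2}$, and the curve is $(1-\kappa^2)^{-1/2}$-efficient. Orient the foliation, in a double cover if necessary, and apply (a) to the unit speed flow.

Part (c) follows by applying (a) to the gradient flow of $\omega$.
\end{proof}

\section{Examples}

The two examples below show how each class of leaves arises from geodesic foliations in $\HH^3$, where no invariant probability measure is available to exclude it.

\begin{example}\label{ex:wild}
For $y\in\R$, let $P_y$ be the vertical plane over the line $\R+iy$. Given a smooth function $f\colon\R\to\R$, foliate each $P_y$ by the geodesics which end at $f(y)+iy$. The result is a smooth foliation of $\HH^3$ by geodesics.

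Now take $f_j(y)=j\sin(jy)$. The corresponding families converge to the set of \emph{all} oriented geodesics in the planes $P_y$, so a whole circle of limiting geodesics passes through every point. Those with finite endpoints are wild, and they cover $\HH^3$. The half-planes which they bound in the $P_y$ are the walls of Lemma~\ref{lem:wild}.
\end{example}

\begin{example}
For small real $s$ and $u$, consider the geodesic from $s$ to $i/u$. At $s=u=0$ the two Jacobi fields in the proof of Lemma~\ref{lem:tame} are orthogonal. So these geodesics foliate a neighborhood of any given point of $(0,\infty)$. They are all tame, and the unit speed flow along them preserves volume. Thus the growth of Jacobi fields, which was enough for Lemma~\ref{lem:wild}, cannot by itself rule out tame leaves.
\end{example}

\section{History}

Zeghib's paper \cite{Zeghib} contains both the nonexistence of geodesic foliations and the observation that flows transverse to a fibration are quasigeodesic. The question answered here lies between these two facts. We do not know of a place where it was posed in print, or of an earlier lower bound independent of the manifold.

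Several related results are known. Han \cite{Han} discusses the nonexistence of harmonic $1$-forms of constant length on closed hyperbolic $3$-manifolds and its relation to Zeghib's theorem. Corollary~\ref{cor:main}(c) makes this uniform and does not require harmonicity. Parlak and Segerman \cite{PS} compare closed orbits with closed geodesics up to isotopy. In codimension one, Hass \cite{Hass} found fibered hyperbolic $3$-manifolds whose fibers cannot be made even approximately minimal.

Some ingredients of the proof are adapted from earlier work. The existence of the paths in Lemma~\ref{lem:link} is a variant of Calegari's lemma that the fibers of the endpoint maps have unbounded components \cite[Lemma~4.8]{Calegari}. Passing from a sequence of manifolds to an invariant random object is standard in the theory of Benjamini--Schramm convergence; see \cite{AB}. Principle \eqref{eq:average} is a simple form of mass transport \cite{BS}. Step~3 of Lemma~\ref{lem:wild} is the invariant random version of the fact that a geodesic lamination on a closed surface has zero area \cite[Section~8.5]{Thurston}. Finally, the idea of combining differentiability with recurrence to show that a rectifiable curve is round is familiar from Bowen's theorem on quasicircles \cite{Bowen}.

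\end{document}
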